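\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ord}{\operatorname{ord}_{\fp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[Nonvanishing modulo $p$ for $U(2,1)$ and $\mathrm{GSp}_4$]{Nonvanishing modulo $p$ of anticyclotomic $L$-values for $U(2,1)$ and $\mathrm{GSp}_4$}
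\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonvanishing theorem modulo $p$ for the standard $L$-functions of stable holomorphic cusp forms of vector weight on unitary groups of signature $(2,1)$ over CM fields. In an anticyclotomic tower of $\ell$-power conductor, a positive proportion of the normalized central values have bounded $p$-adic valuation for every $p\neq\ell$, and a positive proportion are $p$-adic units for all but finitely many $p$. The theorem applies to the symmetric square of every elliptic curve over $\Q$ without complex multiplication.

We also prove an analogue for ring class twists of spinor $L$-functions of Siegel modular forms of degree two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Eisenstein measures produce congruences between special values of $L$-functions. Katz's measure \cite{Ka} does this for Hecke characters of CM fields. Eischen's vector-weight measure \cite{Ei} does it for automorphic forms on unitary groups, and it underlies the $p$-adic $L$-functions of \cite{EHLS}. These constructions leave open whether the values are nonzero modulo $p$. By the Bloch--Kato conjecture, this should govern the vanishing of the corresponding Selmer groups.

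For $\GL_1$ and $\GL_2$, much is known about this question in towers of twists of $\ell$-power conductor. Washington \cite{Wa} and Sinnott \cite{Si} treated Dirichlet characters. Hida \cite{Hi}, Finis \cite{Fi} and Hsieh \cite{Hs} treated Hecke characters of CM fields. Vatsal \cite{Va} and Chida--Hsieh \cite{CH} treated anticyclotomic twists of modular forms. Each of these proofs reduces to a sum of a \emph{bounded} number of values of a fixed function. For unitary groups in three or more variables, the sums supplied by the Eisenstein measure grow longer with the conductor, and the argument does not apply.

The main result of this paper, Theorem \ref{main}, is a nonvanishing theorem modulo $p$ for unitary groups in three variables. Let $K$ be a CM field, and let $\pi$ be a holomorphic cuspidal representation of $U(2,1)$ whose base change $\Pi$ to $\GL_3(\A_K)$ is cuspidal. We impose no condition on the level of $\pi$ and no ordinarity condition. The Fourier--Jacobi expansion of $\pi$ provides a Hecke character $\chi$ with $L(\frac12,\Pi\otimes\chi)\ne0$. We consider the ratios
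\begin{align}\label{Ldef}
\LL(\nu)=\frac{L(\frac12,\Pi\otimes\chi\nu_K)}{L(\frac12,\Pi\otimes\chi)},
\end{align}
where $\nu_K$ runs over the anticyclotomic characters of finite order ramified only at a good inert prime $\fl\mid\ell$ of degree one. We prove that \emph{a positive proportion of the numbers $\LL(\nu)$ are $\fp$-adic units}, for every prime $\fp$ of $\Qb$ not dividing
\begin{align*}
M_0\,\ell\,(\ell^2-1)(\lambda+\ell^3+1).
\end{align*}
Here $M_0$ is a positive integer depending only on $\pi$ and $\chi$, and $\lambda$ is the Hecke eigenvalue of $\pi$ at $\fl$. The last factor is never zero. At each of the remaining primes $\fp\nmid\ell$, a positive proportion of the $\LL(\nu)$ have bounded valuation. Theorem \ref{siegel} is an analogue for Siegel modular forms of degree two.

\subsection{Applications and context}

To our knowledge, the published theorems of this kind all concern $L$-functions of $\GL_1$ or $\GL_2$, or products of these. This includes the recent work of He--Yan \cite{HY} and Kwon \cite{Kw}, which uses modular symbols. Corollary \ref{sym} gives a concrete new case: the symmetric square of an elliptic curve, over any imaginary quadratic field.

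Our conclusion is weaker than those of Washington and Vatsal, since we obtain a positive proportion of the twists rather than all but finitely many. We do not treat $\ell=p$, which is the question of the $\mu$-invariant, or unitary groups in more than three variables.

\subsection{Overview and structure of the paper}

The idea is to compute one value of a Fourier--Jacobi coefficient of index $\ell^{2n}$ in two ways. First, it is a weighted sum of square roots of the $\LL(\nu)$. Second, it is a Fourier coefficient of a fixed Hilbert modular form, so it satisfies a linear recurrence in $n$. The recurrence can be run backwards, and it is periodic modulo every power of $\fp$. Hence the sum over the characters of a very large conductor is congruent to a formal sum at $n=0$ or $n=1$. A combination of these two formal sums can be evaluated exactly, and it is not zero.

Section \ref{s2} contains conventions and background. The deepest input is the formula of Boisseau, Lu and Xue \cite{BLX} for Fourier--Jacobi periods. Section \ref{s3} chooses local vectors and produces the square roots. It builds on Shintani's primitive theta functions (see \cite{MS}) and on the work of Gelbart and Rogawski \cite{GR}. Section \ref{s4} evaluates the sum and runs the recurrence backwards, which is the main new step. Expanding one period along two subgroups is the principle behind spectral reciprocity formulas \cite{Re}. Section \ref{s5} proves the main theorem. There we pass from one character to many by Galois conjugation, as in \cite{Wa,Si,Va}. Section \ref{s6} treats Siegel modular forms.

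\section{Conventions and Background}\label{s2}

\subsection{Conventions}

Let $K$ be a CM field and $E$ its maximal totally real subfield. Fix $\delta\in K^\times$ with $\bar\delta=-\delta$. We write $\A$ for the adeles of $E$, and $[R]=R(E)\backslash R(\A)$ for a group $R$ over $E$. We regard $\Qb$ as a subfield of $\C$. The letter $\fp$ denotes a prime of $\Qb$ above $p$. Our $L$-functions omit the archimedean factors, and a superscript indicates further omitted places.

\begin{lem}\label{rec}
Let $(a_n)_{n\geq0}$ be a $\fp$-adically bounded sequence of algebraic numbers that satisfies a linear recurrence with constant coefficients. Then it is eventually periodic modulo every power of $p$. If the sequence is indexed by $\Z$, and is bounded and satisfies the recurrence on all of $\Z$, then it is periodic modulo every power of $p$.
\end{lem}

\begin{proof}
The coefficients of the recurrence solve linear equations over $\Qb$, so we may take them to be algebraic. Then all the $a_n$ lie in one number field. Let $\OO$ be the ring of integers of its completion at $\fp$. The shifts of the sequence span a bounded $\OO$-submodule $\Lambda$ of a finite-dimensional space. So the shift acts on each of the finite sets $\Lambda/p^e\Lambda$. In the second case it acts bijectively.
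\end{proof}

\subsection{Background concerning unitary groups of signature $(2,1)$}

\subsubsection{The groups}
Let $G$ be the unitary group over $E$ of the antidiagonal hermitian matrix with entries $1,1,1$. Its standard maximal unipotent subgroup $N$ consists of the matrices
\begin{align*}
\nn(w,z)=\begin{pmatrix}1&w&\delta z-w\bar w/2\\0&1&-\bar w\\0&0&1\end{pmatrix},\qquad w\in K,\ z\in E.
\end{align*}
We have $\nn(w,z)\nn(w',z')=\nn(w+w',z+z'+(\bar ww'-w\bar w')/2\delta)$. So $N$ is a Heisenberg group with center $Z=\{\nn(0,z)\}$. Let $H=U(1)$, embedded by $u\mapsto\diag(1,u,1)$, and let $J=NH$. For finite $v$, let $H_v^\circ$ be the maximal compact subgroup of $H(E_v)$. It equals $H(E_v)$ unless $v$ splits in $K$. For split $v$, fix $\varpi_v\in H(E_v)$ generating $H(E_v)/H_v^\circ$. We embed $\SL_2$ in $G$ by
\begin{align*}
\begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto\begin{pmatrix}a&0&\delta b\\0&1&0\\c/\delta&0&d\end{pmatrix}.
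\end{align*}
Its upper unipotent subgroup is $Z$.

\subsubsection{Holomorphic forms}\label{hol}
Until Section \ref{s6}, $\pi$ is an irreducible cuspidal representation of $G(\A)$. We assume that its standard base change $\Pi$ is cuspidal, and that $\pi_\infty$ is in the holomorphic discrete series for some CM type of $K$. Then $\pi$ is tempered at every place and has multiplicity one \cite{Ro,Ca}.

At an archimedean place $v$, let $E_{ij}\in\mathfrak{gl}_3(\C)$ be the matrix units for the orthogonal basis $e_1+e_3,\ e_2,\ e_1-e_3$. Holomorphy means that $\pi_v$ contains an eigenvector $\varphi_v$ of the $E_{ii}$ that is killed by $E_{31}$, $E_{32}$ and $E_{12}$. It is unique up to a scalar. Put $\varphi_\infty=\otimes_{v\mid\infty}\varphi_v$ and $V=\varphi_\infty\otimes\pi_f\subset\pi$. The forms $\varphi\in V$ have two properties that we will use.
\begin{enumerate}
\item[(H1)] For $g\in G(\A_f)$, the function $h\mapsto\varphi(hg)$ on $\SL_2(\A)$ is a holomorphic Hilbert modular form.
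\item[(H2)] For $v\mid\infty$, $\varphi$ is an eigenvector of $H(E_v)$ and is killed by $E_{12}+E_{32}$. This element lies in the complexified Lie algebra of $N$. It acts on a Schr\"odinger representation as a creation or annihilation operator, so its kernel there is at most a line.
\end{enumerate}

\subsubsection{Fourier--Jacobi periods}\label{fj}
For a nontrivial character $\psi$ of $E\backslash\A$, put
\begin{align*}
W_\varphi(g)=\int_{E\backslash\A}\varphi(\nn(0,z)g)\overline{\psi(z)}\,dz.
\end{align*}
The $\psi$-eigenspace of $Z(\A)$ in $L^2([N])$ is irreducible. So the $\psi$-eigenspace in $L^2([J])$ is the orthogonal sum of the representations $\omega\otimes\nu$. Here $\omega$ is any one constituent (a Weil representation), and $\nu$ runs over the characters of $[H]$. We write the functions in $\omega$ as $j\mapsto\theta(\omega(j)\xi)$, and we define
\begin{align*}
P(\varphi,\xi,\nu)=\int_{[J]}\varphi(j)\,\overline{\theta(\omega(j)\xi)\nu(j)}\,dj.
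\end{align*}
The representation $\omega$ determines a conjugate-symplectic Hecke character $\chi$ of $K$. We normalize it so that the $L$-function attached to $P(\cdot,\cdot,\nu)$ in \cite{GGP} is $L(s,\Pi\otimes\chi\nu_K)$, with $\nu_K(x)=\nu(\bar x/x)$. The values of $\chi$ on finite ideles are algebraic, so $\omega_v$ has a model over $\Qb$ for finite $v$.

We call $\chi$ \emph{admissible} if it comes from a pair $(\psi,\omega)$ such that $P(\varphi,\xi,1)\neq0$ for some $\varphi\in V$ and some $\xi$. Admissible characters always exist. Indeed, $G(E)$ is dense in $G(E_\infty)$, so some $\varphi\in V$ has $\varphi(1)\neq0$. By (H2), the constant term of $\varphi|_{N(\A)}$ along $Z$ is a holomorphic function on a compact complex torus. It is therefore constant, and it vanishes by cuspidality. So $W_\varphi(1)\ne0$ for some $\psi\neq 1$, and $W_\varphi|_{J(\A)}$ has a nonzero component.

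We fix an admissible $\chi$ and a corresponding pair $(\psi,\omega)$. Since $\pi_v$ is tempered, the integrals
\begin{align*}
\alpha_v(\varphi_v,\xi_v,\nu_v)=\int_{J(E_v)}\langle\pi_v(j)\varphi_v,\varphi_v\rangle\,\overline{\langle\omega_v(j)\xi_v,\xi_v\rangle\nu_v(j)}\,dj
\end{align*}
converge absolutely. The following is the refined Gan--Gross--Prasad formula for $U(3)\times U(1)$, with all the factors that do not depend on $\nu$ collected in one constant.

\begin{thm}[Boisseau--Lu--Xue \cite{BLX}]\label{blx}
Let $T$ be a finite set of places, containing those above $2\infty$, outside which $K$, $\psi$, $\pi$ and $\omega$ are unramified and $\delta$ is a unit. There is a constant $C_T\ne0$ such that
\begin{align*}
|P(\varphi,\xi,\nu)|^2=C_T\,L^T(\tfrac12,\Pi\otimes\chi\nu_K)\prod_{v\in T}\alpha_v(\varphi_v,\xi_v,\nu_v)
\end{align*}
for all $\nu$ unramified outside $T$ and all pure tensors $\varphi$, $\xi$ whose components outside $T$ are the spherical unit vectors.
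\end{thm}

In particular $L(\frac12,\Pi\otimes\chi)\ne0$, and no $\alpha_v(\cdot,\cdot,1)$ vanishes identically. For $v\mid\infty$, we let $\xi_v$ span the line in (H2). Then $\alpha_v(\varphi_v,\xi_v,1)\neq0$.

\subsubsection{Arithmeticity}
Let $V^{\mathrm{alg}}$ be the set of $\varphi\in V$ such that $W_\varphi(g)\in\Qb$ for all $g\in G(\A_f)$. We need the following form of the algebraic theory of $q$-expansions.

\begin{prop}\label{arith}
The space $V^{\mathrm{alg}}$ is a $\Qb$-structure on $V$. For each $\varphi\in V^{\mathrm{alg}}$, there are an integer $d\geq1$ and a number field $L$ with the following properties. Let $\fl\mid\ell$ be a prime of $E$, inert in $K$, at which $\varphi$ is spherical, and let $g\in G(E_\fl)$.
\begin{enumerate}
\item The number $dW_\varphi(g)$ is integral away from $\ell$.
\item For $\sigma\in\Gal(\Qb/L)$, we have $\sigma W_\varphi(g)=W_\varphi(xgx^{-1})$ with $x=\diag(s\bar s,s,1)$. Here $s\in\OO_{K,\fl}^\times$ depends only on $\sigma$ and $\fl$, and $s\bar s$ is the value of the $\ell$-adic cyclotomic character at $\sigma$.
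\end{enumerate}
\end{prop}

\begin{proof}
An element of $V$ is a coordinate of a vector-valued holomorphic cusp form. Such a form is an algebraic section of an automorphic vector bundle on some components of a moduli space of polarized abelian varieties with $\OO_K$-action and level structure \cite{Sh,La,EHLS}. The sections defined over $\Qb$ give a $G(\A_f)$-stable $\Qb$-structure $V'$ on $V$.

The embedding of $\SL_2$ in $G$ corresponds to the map $\mathcal A\mapsto(\mathcal A\otimes_{\OO_E}\OO_K)\times B$ of moduli problems. Here $\mathcal A$ is a Hilbert--Blumenthal abelian variety, and $B$ is a fixed abelian variety with CM by $\OO_K$. We take $B$ over a number field where it has good reduction everywhere. The form $h\mapsto\varphi(hg)$ is obtained by composing the level structure with $g$. Let $\mathcal A$ be the Tate object \cite[Section 1.1]{Ka}. One coefficient of the resulting $q$-expansion is $\Omega W_\varphi(g)$, where $\Omega\in\C^\times$ is independent of $\varphi$ and $g$. So $\Omega V'\subseteq V^{\mathrm{alg}}$.

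The map $\varphi\mapsto W_\varphi|_{G(\A_f)}$ is nonzero, because $J(\A_f)$ has dense image in $[J]$. It is injective because $\pi_f$ is irreducible. Thus $V^{\mathrm{alg}}\otimes\C\to V$ is injective, and $V^{\mathrm{alg}}=\Omega V'$.

Normalizing over the moduli stack of polarized abelian schemes gives a model of our moduli space of finite type over a ring of integers. After multiplication by a positive integer, a section in $V'$ is integral on this model. An element $g\in G(E_\fl)$ changes the test object by a quasi-isogeny that is an isomorphism away from $\ell$. So the new test object is still an integral point away from $\ell$, with the same lattice of differentials. This proves (1).

Choose $L$ so that the section, $B$, the differentials on $B$, and the finite level structure are defined over $L$. Let $\sigma$ act on the coefficients of $q$-expansions. It acts on the $\fl$-adic Tate module of $B$ by a unit $s$, and the Weil pairing shows that $s\bar s$ is the cyclotomic character. It acts on the Tate module of the Tate object by $\diag(s\bar s,1)$. So it replaces the level structure given by $g$ with the one given by $xg$. Since $x$ is an integral similitude, this is the level structure given by $xgx^{-1}$. This proves (2).
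\end{proof}

\section{Fourier--Jacobi coefficients on unitary groups}\label{s3}

Let $u_1,\ldots,u_h\in H(\A_f)$ represent the finite group
\begin{align*}
\G_0=H(E)\backslash H(\A)/H(E_\infty)\textstyle\prod_vH_v^\circ.
\end{align*}
We take them to be supported at finitely many split places. Fix a set $S$ that contains these places and satisfies the conditions on $T$ in Theorem \ref{blx}.

Let $\fl\notin S$ be a prime that is inert in $K$ and has $E_\fl=\Q_\ell$. Put
\begin{align*}
\G=H(E)\backslash H(\A)/H(E_\infty)\textstyle\prod_{v\neq\fl}H_v^\circ.
\end{align*}
This is the product of $\Z_\ell$ and a finite group. Write $\OO=\OO_{K,\fl}$ and $H_0=H(E_\fl)$, and put $H_m=H_0\cap(1+\ell^m\OO)$ for $m\geq1$. A character has \emph{conductor} $\fl^m$ if $m$ is minimal such that it is trivial on $H_m$. Let $\X_n$ be the set of characters of $\G$ of conductor $\fl^{2n}$, and let $\X_{\le n}=\X_0\cup\cdots\cup\X_n$.

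In this section we attach to each $\nu\in\X_n$ a number $c(\nu)$ which is essentially a square root of $\LL(\nu)$.

\subsection{The vectors at finite places in $S$}

By the Stone--von Neumann theorem, the $(Z(E_v),\psi_v)$-coinvariants of $\pi_v$ have the form $\omega_v\otimes\FJ_v$, for a smooth representation $\FJ_v$ of $H(E_v)$. The coinvariants of $\FJ_v$ under any character have dimension at most one \cite{GR,GGP}. The hermitian form
\begin{align*}
\int_{E_v}\langle\pi_v(\nn(0,z))\varphi,\varphi'\rangle\overline{\psi_v(z)}\,dz
\end{align*}
factors through $\omega_v\otimes\FJ_v$. There it is the product of the inner product of $\omega_v$ and an invariant form $B_v$ on $\FJ_v$. If $\varphi_v$ has image $\xi_v\otimes x$, then Schur orthogonality gives
\begin{align}\label{schur}
\alpha_v(\varphi_v,\xi_v,\nu_v)=\mathrm{const}\cdot\|\xi_v\|^4\int_{H(E_v)}B_v(ux,x)\overline{\nu_v(u)}\,du.
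\end{align}
Let $M_v$ be the space of $H_v^\circ$-invariants in $\FJ_v$.

\begin{lem}\label{Svec}
There is a vector $x_v\in M_v$, rational over $\Qb$, with $B_v(x_v,x_v)\neq0$ and the following properties. If $v$ is not split, then $x_v$ spans $M_v$. If $v$ is split, then $B_v(\varpi_v^kx_v,x_v)=0$ for $k\neq0$, and $M_v/\C[\varpi_v^{\pm1}]x_v$ is finite-dimensional.
\end{lem}

\begin{proof}
If $v$ is not split, then $\dim M_v\le1$. The form $B_v$ is nonzero on $M_v$ because $\alpha_v(\cdot,\cdot,1)\neq0$.

If $v$ is split, identify $G(E_v)$ with $\GL_3(E_v)$ and interchange the first two basis vectors. Then $Z$ is the root group $(2,3)$ and $H=\{\diag(u,1,1)\}$. The tempered representation $\pi_v$ is generic. Its inner product is the $L^2$ product of the Whittaker functions $W(\diag(g,1))$, with $g$ in $\GL_2(E_v)$ modulo its upper unipotent subgroup \cite{Be}. The group $Z$ acts on these functions through $\psi_v(g_{22}z)$. By Fourier inversion, the hermitian form above is the $L^2$ product of their restrictions to
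\begin{align*}
g=\begin{pmatrix}a&0\\y&1\end{pmatrix}
\end{align*}
for the measure $|a|^{-1}d^\times a\,dy$. The group $N$ acts on the variable $y$ by the Schr\"odinger representation. Thus $\FJ_v$ is the space of functions $a\mapsto W(\diag(a,1,1))$, which contains $C_c^\infty(E_v^\times)$ with finite codimension \cite{BZ,CPS}. The form $B_v$ is a weighted $L^2$ product, and $H(E_v)$ acts by translation twisted by a character. Let $x_v$ be a nonzero $\Qb$-valued function in $M_v$ supported on the units.
\end{proof}

For finite $v\in S$, choose a nonzero $\Qb$-rational vector $\xi_v$ and a $\Qb$-rational vector $\varphi_v$ with image $\xi_v\otimes x_v$. By \eqref{schur}, $\alpha_v(\varphi_v,\xi_v,\nu_v)$ is nonzero, and it is the same for all $\nu_v$ trivial on $H_v^\circ$. Using spherical vectors outside $S$, we obtain
\begin{align*}
\varphi=\otimes_v\varphi_v\in V^{\mathrm{alg}},\qquad \xi=\otimes_v\xi_v.
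\end{align*}
These vectors are fixed from now on, and they do not depend on $\fl$. By Theorem \ref{blx}, $P(\varphi,\xi,1)\ne0$.

The split places in $S$ contribute some factors that we need to control. Call a function of $\nu$ an \emph{$S$-factor} if it has the form $\prod_vf_v(\nu(\varpi_v))$, where $v$ runs over these places and the $f_v\in\Qb(X)^\times$ do not depend on $\fl$. (If there are no such places, we allow a constant in $\Qb^\times$.)

\begin{lem}\label{Sfac}
Let $\fp\nmid\ell$. An $S$-factor has constant valuation at $\fp$ outside a finite set of characters of $\G$. This constant is zero for $p$ outside a finite set that does not depend on $\fl$.
\end{lem}

\begin{proof}
An element of $H(E)$ whose component at $\fl$ is trivial is itself trivial. So $\varpi_v$ has infinite order in $\G$, and $\nu\mapsto\nu(\varpi_v)$ has finite fibers. The values $\nu(\varpi_v)$ are roots of unity whose orders have bounded $p$-part. Hence only finitely many of them lie in any residue disc. Away from finitely many residue discs, the valuation of $f_v$ is its Gauss valuation, which is zero for almost all $p$.
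\end{proof}

\subsection{The vectors at $\fl$}

Put $t=\diag(\ell,1,\ell^{-1})\in G(E_\fl)$ and $N_n=t^nN(\Z_\ell)t^{-n}$. Write $\rho(w)=\omega_\fl(\nn(w,0))$, and let $\xi_0$ be the spherical unit vector of $\omega_\fl$. The vectors $\rho(w)\xi_0$, for $w$ in a set of representatives of $K_\fl/\OO$, form an orthonormal basis. Those with $w\in\ell^{-n}\OO$ span the $N_n$-invariants.

\begin{lem}\label{weights}
For $n\geq1$, the span of the $\rho(w)\xi_0$ with $w\in\ell^{-n}\OO^\times$ is the sum of the characters of $H_0$ of conductor $\fl^{2n}$, each occurring once.
\end{lem}

\begin{proof}
We have $\omega_\fl(u)\rho(w)\xi_0=\rho(u^{-1}w)\xi_0$. So the line through $\rho(w)\xi_0$ has stabilizer $H_n$, which acts on it by
\begin{align}\label{stab}
u\mapsto\psi_\fl\bigl(w\bar w(u-\bar u)/2\delta\bigr).
\end{align}
The map $u\mapsto(u-\bar u)/2\delta$ identifies $H_n/H_{2n}$ with $\ell^n\Z_\ell/\ell^{2n}\Z_\ell$. The $H_0$-orbits of these lines are classified by $w\bar w\in\ell^{-2n}\Z_\ell^\times$ modulo $\ell^{-n}\Z_\ell$. Hence each faithful character of $H_n/H_{2n}$ arises from exactly one orbit. That orbit spans the induced representation of $H_0$.
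\end{proof}

For $\nu\in\X_n$ with $n\ge1$, choose $w$, depending only on $\nu_\fl$, such that \eqref{stab} is the restriction of $\bar\nu$. Put
\begin{align}\label{xinu}
\xi_\nu=\sum_{u\in H_0/H_n}\nu(u)\rho(u^{-1}w)\xi_0,\qquad\text{so that}\quad\|\xi_\nu\|^2=(\ell+1)\ell^{n-1}.
\end{align}
This vector spans the $H_0$-invariants of $\omega_\fl\otimes\nu_\fl$. Another choice of $w$ multiplies it by a root of unity. For $\nu\in\X_0$, put $\xi_\nu=\xi_0$.

The double coset $G(\Z_\ell)tG(\Z_\ell)$ is the union of $\ell^4+\ell$ cosets $\gamma G(\Z_\ell)$, with representatives
\begin{align}\label{cosets}
yt\quad(y\in N_0/N_1),\qquad \nn(0,b/\ell)\quad(0<b<\ell),\qquad t^{-1}.
\end{align}
Let $\lambda$ be its eigenvalue on the spherical unit vector $\varphi_\fl$. If $\Pi_\fl$ has Satake parameters $\beta,1,\beta^{-1}$, then $\lambda=\ell^2(\beta+\beta^{-1})+\ell-1$. Since $|\beta|=1$,
\begin{align*}
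\kappa:=\lambda+\ell^3+1\geq\ell(\ell-1)^2>0.
\end{align*}
Since $\chi_\fl(\ell)=-1$, we also have
\begin{align}\label{euler}
L_\fl(\tfrac12,\Pi\otimes\chi)^{-1}=(1+\ell^{-1})(1+\beta\ell^{-1})(1+\beta^{-1}\ell^{-1})=(\ell+1)\kappa\,\ell^{-4}.
\end{align}

\begin{lem}\label{local}
For $\nu\in\X_n$ with $n\ge1$,
\begin{align*}
\alpha_\fl(\pi(t^n)\varphi_\fl,\xi_\nu,\nu_\fl)=\kappa\,\ell^{-4n-3}\,\|\xi_\nu\|^2\,\alpha_\fl(\varphi_\fl,\xi_0,1).
\end{align*}
\end{lem}

\begin{proof}
Let $\Phi(g)=\langle\pi(g)\varphi_\fl,\varphi_\fl\rangle$ and $\Phi_j=\Phi(t^j)$. Normalize the absolute value by $|\ell|=\ell^{-1}$. Then $\Phi(\nn(w,z))=\Phi_j$, where $\ell^j=\max(1,|w|^2,|z|)$. Give $H_0$, $\OO$ and $\Z_\ell$ volume one. For every $n\geq0$, the integral on the left equals
\begin{align*}
\int_{K_\fl}F_n(w)\overline{\langle\rho(w)\xi_\nu,\xi_\nu\rangle}\,dw,\qquad F_n(w)=\int_{\Q_\ell}\Phi(\nn(\ell^{-n}w,\ell^{-2n}z))\overline{\psi_\fl(z)}\,dz.
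\end{align*}
If $w\notin\OO$, then the value of $\Phi$ here is unchanged when $z$ is translated by $\ell^{-1}\Z_\ell$, so $F_n(w)=0$. Moreover $F_n$ depends only on $|w|$ and is constant on $\ell^n\OO$. So $F_n=\sum_{j=0}^n\gamma_j1_{\ell^j\OO}$ for some numbers $\gamma_j$.

The operator $\int_{\ell^j\OO}\rho(w)\,dw$ is $\ell^{-2j}$ times the projection onto the $N_j$-invariants. It kills $\xi_\nu$ for $j<n$. So the integral is $\gamma_n\ell^{-2n}\|\xi_\nu\|^2$. For $n=0$, we get $\gamma_0=1-\Phi_1$. For $n\geq1$, we get
\begin{align*}
\gamma_n=F_n(0)-F_n(\ell^{n-1})=\ell^{-2n}\bigl(1+(\ell-1)\Phi_1-\ell\Phi_2\bigr).
\end{align*}
By \eqref{cosets}, $\lambda=(\ell^4+\ell)\Phi_1$ and $\lambda\Phi_1=\ell^4\Phi_2+(\ell-1)\Phi_1+1$. These relations give
\begin{align*}
\ell^3\bigl(1+(\ell-1)\Phi_1-\ell\Phi_2\bigr)=\kappa(1-\Phi_1),
\end{align*}
and the lemma follows.
\end{proof}

\subsection{Global coefficients}

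Write $\xi=\xi^\fl\otimes\xi_0$. For $j\in J(\A)$, put
\begin{align*}
W_n(j)=W_\varphi(jt^n),\qquad\theta_\nu(j)=\theta\bigl(\omega(j)(\xi^\fl\otimes\xi_\nu)\bigr)\nu(j).
\end{align*}
We claim that there are numbers $c_n(\nu)$ such that
\begin{align}\label{expand}
W_n=\sum_{\nu\in\X_{\le n}}c_n(\nu)\theta_\nu.
\end{align}
To see this, consider a nonzero component of $W_n$ in some $\omega\otimes\nu$. At each place $v\neq\fl$ it lies in the line through $\xi_v$, and $\nu_v$ is trivial on the maximal compact subgroup. This follows from (H2) for $v\mid\infty$, from the choice of $\varphi_v$ for finite $v\in S$, and from invariance under $J(\OO_{E,v})$ for $v\notin S$. At $\fl$, the component is invariant under $N_nH_0$. So the claim follows from Lemma \ref{weights}.

For $\nu\in\X_n$, put $c(\nu)=c_n(\nu)$. Since $P(\varphi,\xi,1)\neq0$, we may scale $\xi_\infty$ so that $c(1)=1$.

\begin{prop}\label{formula}
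For $\nu\in\X_n$ with $n\geq1$,
\begin{align*}
\frac{L^S(\frac12,\Pi\otimes\chi\nu_K)}{L^S(\frac12,\Pi\otimes\chi)}=\ell^{5n-2}(\ell+1)^2\,c(\nu)\overline{c(\nu)}.
\end{align*}
\end{prop}

\begin{proof}
By \eqref{expand}, $P(\pi(t^n)\varphi,\xi^\fl\otimes\xi_\nu,\nu)=c(\nu)\|\xi_\nu\|^2P(\varphi,\xi,1)$. Apply Theorem \ref{blx} to both periods, with $T=S\cup\{\fl\}$. The local integrals at $S$ cancel, and Lemma \ref{local} gives
\begin{align*}
\frac{L^T(\frac12,\Pi\otimes\chi\nu_K)}{L^T(\frac12,\Pi\otimes\chi)}=\kappa^{-1}\ell^{4n+3}\|\xi_\nu\|^2|c(\nu)|^2.
\end{align*}
The Euler factor of $\Pi\otimes\chi\nu_K$ at $\fl$ is $1$. Now use \eqref{xinu} and \eqref{euler}.
\end{proof}

\subsection{Arithmetic of the coefficients}

By strong approximation for $N$, we can choose elements $r_i\in N(\A_f)u_i$, supported at finitely many split places, with $\theta_1(r_i)\neq0$. By \eqref{expand}, the average over $i$ of $W_0(r_i)/\theta_1(r_i)$ is $c(1)=1$. We let $r$ be one of the $r_i$ with
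\begin{align*}
W_0(r)\neq0.
\end{align*}
Next, let $\varphi'\in V^{\mathrm{alg}}$ be spherical outside $S$, with image $(\otimes\xi_v)\otimes h^{-1}\sum_iu_i(\otimes x_v)$ at the finite places in $S$. Replacing $\varphi$ by $\varphi'$ multiplies $c_0(\nu)$ by $h^{-1}\sum_i\nu(u_i)$. Hence
\begin{align*}
W_{\varphi'}|_{J(\A)}=\theta_1.
\end{align*}
In particular the $\theta_1(r_i)$ are algebraic. None of these choices depends on $\fl$.

\begin{prop}\label{galois}
There are an integer $d\geq1$ and a number field $L$, independent of $\fl$, such that the following hold for $\nu\in\X_n$ with $n\geq1$.
\begin{enumerate}
\item The numbers $d\,\theta_\nu(r)$ and $d(\ell+1)c(\nu)$ are algebraic and integral away from $\ell$.
\item For $\sigma\in\Gal(\Qb/L)$, the number $\sigma c(\nu)$ is a root of unity times $c(\nu^\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Proposition \ref{arith} to the finitely many forms $\pi(r_i)\varphi$ and $\pi(r_i)\varphi'$. By \eqref{xinu}, $\theta_\nu(r)$ is a sum of roots of unity times values $W_{\varphi'}(ry)$ with $y\in N(E_\fl)$. This proves the claim about $\theta_\nu(r)$.

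For $w\in K_\fl$, put
\begin{align*}
I_i(w)=\int_{N_0}W_\varphi\bigl(r_i\,y\,\nn(-w,0)\,t^n\bigr)\,dy,
\end{align*}
where $N_0$ has volume one. This is a finite sum with coefficients in $\Z[1/\ell]$. Averaging over $N_0$ projects $\omega_\fl$ onto $\C\xi_0$, so \eqref{expand} gives
\begin{align*}
I_i(w)=\theta_1(r_i)\sum_{\nu'\in\X_{\le n}}c_n(\nu')\nu'(u_i)\langle\xi_{\nu'},\rho(w)\xi_0\rangle.
\end{align*}
The characters $\nu'$ with $\nu'_\fl=\nu_\fl$ are the twists of $\nu$ by the characters of $\G_0$. So, with $w$ as in \eqref{xinu},
\begin{align*}
c(\nu)=\frac1{h(\ell+1)\ell^{n-1}}\sum_{i=1}^h\ \sum_{u\in H_0/H_n}\bar\nu(u_iu)\,\frac{I_i(u^{-1}w)}{\theta_1(r_i)}.
\end{align*}
This proves the rest of (1).

The element $x$ of Proposition \ref{arith} commutes with $t$ and conjugates $\nn(w,z)$ to $\nn(\bar sw,s\bar sz)$. Thus $\sigma I_i(w)=I_i(\bar sw)$, while $\sigma$ fixes $\theta_1(r_i)$. By \eqref{stab}, $\bar sw$ is a permissible choice of $w$ for $\nu^\sigma$. This proves (2).
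\end{proof}

\begin{prop}\label{real}
There is an $S$-factor $f$ such that, for all $n$ and all $\nu\in\X_n$, the number $\overline{c(\nu)}$ is a root of unity times $f(\nu)c(\nu)$.
\end{prop}

\begin{proof}
Conjugating the matrix entries defines an automorphism $g\mapsto\bar g$ of $G$. It fixes $t$, inverts $H$, and sends $\nn(w,z)$ to $\nn(\bar w,-z)$. For a function $F$ on $G(\A)$ or $J(\A)$, put $F^\flat(g)=\overline{F(\bar g)}$. Then $W_{\varphi^\flat}=(W_\varphi)^\flat$ and $\nu^\flat=\nu$.

The involution $\flat$ preserves $\pi$. Indeed, $\pi^\flat$ and $\pi$ have the same components at the finite places by \cite[Chapter 4]{MVW}. At the archimedean places $\flat$ commutes with the operators $E_{ij}$, since they are real matrices. So $\pi^\flat=\pi$ by multiplicity one, and $\flat$ preserves $V$ and $V^{\mathrm{alg}}$.

It also preserves $\omega$. A priori it carries $\omega$ to some $\omega\otimes\varepsilon$. For $v\notin S$ and $u\in H(E_v)$, comparing spherical matrix coefficients gives
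\begin{align*}
\varepsilon(u)\langle\omega_v(u)\xi_v,\xi_v\rangle=\overline{\langle\omega_v(u^{-1})\xi_v,\xi_v\rangle}=\langle\omega_v(u)\xi_v,\xi_v\rangle\neq0.
\end{align*}
So $\varepsilon=1$ by weak approximation. It follows that
\begin{align*}
\overline{P(\pi(t^n)\varphi,\xi^\fl\otimes\xi_\nu,\nu)}=P\bigl(\pi(t^n)\varphi^\flat,(\xi^\fl\otimes\xi_\nu)^\flat,\nu\bigr).
\end{align*}

We compare the vectors on the two sides. On both $\pi$ and $\omega$, the involution is a tensor product of local antilinear maps. It preserves the lines through $\varphi_v$ and $\xi_v$ for $v\mid\infty$ and for $v\notin S$. At $\fl$ it sends $\rho(w)\xi_0$ to $\rho(\bar w)\xi_0$ and preserves each $H_0$-eigenline. So it multiplies $\xi_\nu$ by a root of unity.

For finite $v\in S$, contract the image of $\varphi_v^\flat$ against $\xi_v^\flat$ and average over $H_v^\circ$. This gives a vector $x_v'\in M_v$, which we may scale to be $\Qb$-rational. The period depends on the vectors at $v$ only through the image of $x_v'$ in the $\nu_v$-coinvariants. These coinvariants are spanned by $x_v$, because $\alpha_v(\varphi_v,\xi_v,\nu_v)\ne0$. By Lemma \ref{Svec}, the ratio of the images of $x'_v$ and $x_v$ is constant if $v$ is not split. If $v$ is split, it is a rational function of $\nu(\varpi_v)$ over $\Qb$ with no poles on the unit circle.

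This proves the assertion up to a complex constant. Taking $\nu=1$, for which $c(\nu)=1$, shows that the rational functions are nonzero and that the constant is algebraic.
\end{proof}

\section{Hecke Operators}\label{s4}

We now study the two sequences
\begin{align*}
a_n=W_n(r)\quad(n\geq0),\qquad b_n=\sum_{\nu\in\X_n}c(\nu)\theta_\nu(r)\quad(n\geq2).
\end{align*}
Recall that $a_0\neq0$. By Proposition \ref{arith}, the $a_n$ are algebraic, and they are bounded at every $\fp\nmid\ell$.

\subsection{The Hecke operator of $U(2,1)$}

The first operator isolates the characters of conductor exactly $\fl^{2n}$.

\begin{lem}\label{moment}
For $n\geq2$,
\begin{align}\label{bn}
b_n=a_n-\ell^{-4}(\lambda-\ell+1)a_{n-1}+\ell^{-4}a_{n-2}.
\end{align}
\end{lem}

\begin{proof}
Evaluate the Hecke relation for $W_\varphi$ at $jt^{n-1}$, using \eqref{cosets}. Since $\psi_\fl(b\ell^{2n-3})=1$, we get
\begin{align*}
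\lambda W_{n-1}(j)=\sum_{y\in N_{n-1}/N_n}W_n(jy)+(\ell-1)W_{n-1}(j)+W_{n-2}(j).
\end{align*}
The sum over $y$ is $\ell^4$ times the projection of $W_n$ onto the $N_{n-1}$-invariants. By Lemma \ref{weights}, this projection deletes from \eqref{expand} exactly the terms with $\nu\in\X_n$. Now put $j=r$.
\end{proof}

\subsection{The Hecke operator of $\SL_2$}

The second operator lets us run the sequence backwards. Extend $(a_n)$ to negative indices by the rule
\begin{align}\label{reflect}
a_{-1-n}=-\ell^{2n+1}a_n\qquad(n\geq0).
\end{align}
The new terms are formal, and they are not values of $W_\varphi$.

\begin{lem}\label{twosided}
The sequence $(a_n)_{n\in\Z}$ satisfies a linear recurrence with constant coefficients on all of $\Z$.
\end{lem}

\begin{proof}
Let $F(g)=\varphi(gr)$ for $g\in\SL_2(\A)$. By (H1), $F$ lies in the finite-dimensional space $\mathcal M$ of holomorphic Hilbert modular forms of some fixed weight and some level prime to $\fl$. For $n\geq0$, let $A_n$ be the linear form on $\mathcal M$ given by $\ell^n$ times the value of the $\psi$-Whittaker function at $t^n$. Since $r$ commutes with $t$, we have $A_n(F)=\ell^na_n$.

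The Hecke operator $\mathcal T=\SL_2(\Z_\ell)t\SL_2(\Z_\ell)$ acts on $\mathcal M$. Its coset representatives are $\nn(0,b)t$ for $0\le b<\ell^2$, $\nn(0,b/\ell)$ for $0<b<\ell$, and $t^{-1}$. Put $D=\ell^{-1}(\mathcal T-\ell+1)$. Then
\begin{align*}
A_n\circ D=A_{n+1}+A_{n-1}\quad(n\geq1),\qquad A_0\circ D=A_1-A_0.
\end{align*}
For the second formula we used that $\sum_{0<b<\ell}\psi_\fl(b/\ell)=-1$ and that the Whittaker function vanishes at $t^{-1}$. If we put $A_{-1-n}=-A_n$, then the first formula holds for all $n\in\Z$. By \eqref{reflect}, so does the formula $A_n(F)=\ell^na_n$. The characteristic polynomial of $D$ now gives the recurrence.
\end{proof}

\begin{prop}\label{key}
Let $\fp\nmid\ell$. There is an integer $M\geq2$ such that, for every positive multiple $n$ of $M$,
\begin{align*}
\min(\ord b_n,\ord b_{n+1})\leq\ord\bigl((\ell^2-1)\kappa\,a_0\bigr).
\end{align*}
\end{prop}

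\begin{proof}
Define $b_n$ for all $n\in\Z$ by \eqref{bn}. By \eqref{reflect}, $a_{-1}=-\ell a_0$ and $a_{-2}=-\ell^3a_1$. Therefore
\begin{align*}
b_0&=\bigl(1+\ell^{-3}(\lambda-\ell+1)\bigr)a_0-\ell^{-1}a_1,\\
b_1&=a_1-\ell^{-4}(\lambda+1)a_0.
\end{align*}
The unknown number $a_1$ cancels in the combination
\begin{align}\label{magic}
\ell b_0+b_1=\ell^{-4}(\ell^2-1)(\lambda+\ell^3+1)\,a_0\neq0.
\end{align}
By \eqref{reflect}, the sequence $(a_n)$ is $\fp$-adically bounded on all of $\Z$. By Lemmas \ref{rec} and \ref{twosided}, it is periodic modulo every power of $p$, and hence so is $(b_n)$. Choose a period $M\geq 2$ modulo a power of $p$ whose valuation exceeds that of \eqref{magic}. For $M\mid n$, the number $\ell b_n+b_{n+1}$ then has the same valuation as \eqref{magic}.
\end{proof}

\section{Nonvanishing modulo $p$ of central values}\label{s5}

We say that a set of characters of $\G$ has \emph{positive proportion} if its density among the characters of conductor dividing $\fl^m$ has positive lower limit as $m\to\infty$.

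\begin{thm}[Nonvanishing modulo $p$ for $U(2,1)$]\label{main}
Let $\pi$ be a cuspidal representation of $G(\A)$ with $\pi_\infty$ in the holomorphic discrete series and with cuspidal base change $\Pi$. Let $\chi$ be an admissible character (Section \ref{fj}). There are a finite set $S$ of places of $E$ and an integer $M_0\geq1$ with the following property.

Let $\fl\notin S$ be inert in $K$ with $E_\fl=\Q_\ell$, let $\lambda$ be the Hecke eigenvalue of $\pi$ at $\fl$, and let $\fp\nmid\ell$. Then the numbers $\LL(\nu)$ of \eqref{Ldef} are algebraic for $\nu\in\X=\bigcup_{n\geq1}\X_n$, and:
\begin{enumerate}
\item There is a subset of $\X$ of positive proportion on which $\LL(\nu)$ is nonzero and $\ord\LL(\nu)$ is bounded.
\item Suppose that $M_0$, $\ell^2-1$ and $\lambda+\ell^3+1$ are $\fp$-adic units. Then $\LL(\nu)$ is $\fp$-integral for all but finitely many $\nu\in\X$, and it is a $\fp$-adic unit on a subset of positive proportion.
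\end{enumerate}
\end{thm}

\begin{proof}
The Euler factors of $\Pi\otimes\chi$ have algebraic coefficients, and they have no poles at the center because $\Pi$ is tempered. So $\LL(\nu)$ differs from the left side of Proposition \ref{formula} by an $S$-factor. It is therefore algebraic by Proposition \ref{galois}. By Proposition \ref{real} and Lemma \ref{Sfac}, there is a constant $C_\fp$ such that
\begin{align}\label{val}
\ord\LL(\nu)=2\ord c(\nu)+2\ord(\ell+1)+C_\fp
\end{align}
for all but finitely many $\nu\in\X$. Moreover $C_\fp=0$ for $p$ outside a finite set that does not depend on $\fl$.

Let $d$ and $L$ be as in Proposition \ref{galois}, and let $M$ be as in Proposition \ref{key}. For each $k\geq1$, there is an $n\in\{kM,kM+1\}$ with $\ord b_n\le\ord((\ell^2-1)\kappa a_0)$. Some term of the sum defining $b_n$ has valuation at most $\ord b_n$. So Proposition \ref{galois}(1) gives a character $\nu\in\X_n$ with
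\begin{align}\label{good}
-\ord\bigl(d(\ell+1)\bigr)\leq\ord c(\nu)\leq\ord\bigl(d(\ell^2-1)\kappa\,a_0\bigr).
\end{align}
The lower bound holds for all $\nu\in\X$.

By Proposition \ref{galois}(2), \eqref{good} also holds for $\nu^\sigma$ whenever $\sigma$ lies in the decomposition group of $\fp$ in $\Gal(\Qb/L)$. The image of this group in $\Z_\ell^\times$ contains a positive power of $p$, so it is open. The order of $\nu$ is divisible by $\ell^{2n-1}$. Hence $\nu$ has at least $\epsilon\ell^{2n}$ such conjugates, where $\epsilon>0$ is independent of $n$. The integers $n$ that we have found have bounded gaps, and $\G$ has $O(\ell^m)$ characters of conductor dividing $\fl^m$. So the characters satisfying \eqref{good} have positive proportion. Together with \eqref{val}, this proves (1).

Choose $M_0$ so that $C_\fp=\ord d=\ord a_0=0$ for all $\fp\nmid M_0$. This choice does not depend on $\fl$. Under the hypotheses of (2), both bounds in \eqref{good} are zero, and \eqref{val} reads $\ord\LL(\nu)=2\ord c(\nu)$. This proves (2).
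\end{proof}

\begin{cor}\label{sym}
Let $A$ be an elliptic curve over $\Q$ without complex multiplication, and let $K$ be an imaginary quadratic field. Let $\Pi$ be the base change to $K$ of the symmetric square of $A$, in the unitary normalization. There are a Hecke character $\chi$ of $K$ with $L(\frac12,\Pi\otimes\chi)\neq0$ and an integer $M_0\geq 1$ with the following property. If $\ell\nmid M_0$ is inert in $K$ and
\begin{align*}
p\nmid M_0\,\ell\,(\ell^2-1)\bigl((a_\ell(A)^2-2\ell)^2+\ell(\ell-1)^2\bigr),
\end{align*}
then for each $\fp\mid p$, the number $\LL(\nu)$ is a $\fp$-adic unit for a positive proportion of the characters $\nu$ of $\ell$-power conductor.
\end{cor}

\begin{proof}
The representation $\Pi$ is cuspidal, regular algebraic and conjugate self-dual of orthogonal type. By \cite{Ro}, it is the base change of a stable packet of $G$, all of whose members are cuspidal automorphic. The archimedean packet contains a holomorphic discrete series, so Theorem \ref{main} applies. At a good inert prime, $\beta+\beta^{-1}=(a_\ell(A)^2/\ell-2)^2-2$. Hence $\kappa=(a_\ell(A)^2-2\ell)^2+\ell(\ell-1)^2$.
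\end{proof}

\section{The case of symplectic groups and Siegel modular forms}\label{s6}

A similar comparison of two recurrences works for $\mathrm{GSp}_4$, with Bessel periods in place of Fourier--Jacobi periods. Here we bound the valuations only from above, and the exceptional set of primes is not explicit.

Let $F=\sum_Ta(T)q^T$ be a cuspidal Hecke eigenform of even weight $k$ on $\mathrm{Sp}_4(\Z)$ that is not a Saito--Kurokawa lift. We scale $F$ so that the $a(T)$ are integers of a real number field $L$. The associated representation $\pi_F$ is tempered \cite{We}. Let $K$ be an imaginary quadratic field of discriminant $\Delta$ such that $a(T_0)\neq0$ for some binary form $T_0$ of discriminant $\Delta$. Infinitely many such fields exist \cite{Sa}.

Let $\ell$ be an odd prime that is inert in $K$, and let $\mathrm{Cl}_n$ be the class group of primitive forms of discriminant $\Delta\ell^{2n}$. For a ring class character $\nu$ of conductor $\ell^n$, put
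\begin{align*}
R(\nu)=\sum_{T\in\mathrm{Cl}_n}a(T)\bar\nu(T).
\end{align*}
Since $a$ is real and is invariant under inversion of classes, $R(\nu)$ is real. Choose a character $\nu_0$ of $\mathrm{Cl}_0$ with $R(\nu_0)\neq0$. Write $L(s,F\times\nu)$ for the spinor $L$-function of $\pi_F$ twisted by the automorphic induction of $\nu$. It has degree eight.

\begin{thm}\label{siegel}
We have $L(\frac12,F\times\nu_0)\neq0$. For every $\fp\nmid\ell$, there is a constant $C$ such that, for a positive proportion of the ring class characters $\nu$ of $\ell$-power conductor, the ratio
\begin{align*}
L(\tfrac12,F\times\nu)/L(\tfrac12,F\times\nu_0)
\end{align*}
is a nonzero algebraic number of valuation at most $C$ at $\fp$. We may take $C=0$ for all but finitely many $p$.
\end{thm}

\begin{proof}
\emph{The recurrence from Jacobi forms.} Write $T_0=[m,b,c]$. Then $\ell\nmid m$, since $\ell$ is inert. The forms $T_n=[m,b\ell^n,c\ell^{2n}]$ are primitive, and their classes are compatible under the maps $\mathrm{Cl}_{n+1}\to\mathrm{Cl}_n$. Put $A(y)=\sum_{n\geq0}a(T_n)y^n$.

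The $a(T_n)$ are coefficients of the Fourier--Jacobi coefficient of $F$ of index $m$. Write this Jacobi cusp form as a sum of eigenforms of the Hecke operator at $\ell$. By \cite[Theorem 4.5]{EZ}, an eigenform with eigenvalue $\mu$ contributes to $A(y)$ a constant multiple of
\begin{align*}
\frac{1+\ell^{k-2}y}{1-\mu y+\ell^{2k-3}y^2}.
\end{align*}
By \cite{SZ}, $\mu$ is an eigenvalue on elliptic cusp forms of weight $2k-2$. So by Deligne's bound, the reciprocal roots of the denominator have absolute value $\ell^{k-3/2}$. They are also units away from $\ell$. The rational function $A$ is nonzero and vanishes at infinity. Hence it has a pole $y_0$, with $|y_0|=\ell^{3/2-k}$ and $\ord y_0=0$.

\emph{The recurrence from Bessel functions.} For $\nu$ of conductor $\ell^n$ and $n'\geq n$, let $a^\nu$ denote the $\nu$-component of the function $a$ on $\mathrm{Cl}_{n'}$. Sugano's formula for the spherical Bessel function (\cite{Su}; see also \cite[Section 2]{PSS}) gives
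\begin{align*}
\sum_{i\geq0}a^\nu(T_{n+i})y^i=a^\nu(T_n)\cdot\begin{cases}Q_0(y)&\text{if }n=0,\\ Q(y)&\text{if }n\geq1.\end{cases}
\end{align*}
Here $Q_0$ and $Q$ are rational functions with constant term $1$ that do not depend on $n$ or $\nu$. Each reciprocal pole is $\ell^{k-2}$ times a product of two spinor Satake parameters. Since $\pi_F$ is tempered, $Q_0$ and $Q$ are regular at $y_0$.

Let $b_n$ be the sum of the $a^\nu(T_n)$ over the characters of conductor exactly $\ell^n$. Then
\begin{align*}
A(y)=a(T_0)Q_0(y)+Q(y)\sum_{n\geq1}b_ny^n.
\end{align*}
So $\sum b_ny^n$ is a rational function with a pole at $y_0$. For $n\geq2$, $b_n$ is $a(T_n)$ minus the average of $a$ over the $\ell$ classes above $T_{n-1}$. Thus $b_n\in\OO_L[1/\ell]$.

Since $y_0$ is a $\fp$-adic unit, $b_n$ does not tend to zero $\fp$-adically. By Lemma \ref{rec}, $\ord b_n$ is bounded along an arithmetic progression. For almost all $p$, the reduction of $\sum b_ny^n$ modulo $\fp$ is not a polynomial, and then we can arrange that $\ord b_n=0$ along the progression.

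We have $a^\nu(T_n)=\nu(T_n)R(\nu)/|\mathrm{Cl}_n|$ and $|\mathrm{Cl}_n|=\ell^{n-1}|\mathrm{Cl}_1|$. So for each $n$ in the progression, some $\nu$ of conductor $\ell^n$ satisfies
\begin{align*}
\ord R(\nu)\leq\ord b_n+\ord|\mathrm{Cl}_1|.
\end{align*}
Also $\sigma R(\nu)=R(\nu^\sigma)$ for $\sigma\in\Gal(\Qb/L)$. As in the proof of Theorem \ref{main}, we obtain a set of characters of positive proportion on which $\ord R(\nu)$ is bounded. For almost all $p$, it is zero on this set.

\emph{Passage to $L$-values.} We use the refined Gross--Prasad formula of Furusawa and Morimoto \cite{FM}. Away from $\ell$, the normalized local integrals do not depend on $\nu$ \cite{Li,DPSS}. So for $\nu$ of conductor $\ell^n$, $n\geq0$,
\begin{align*}
\ell^{-2nk}|\mathrm{Cl}_n|^{-2}R(\nu)^2=C'\,L^{\{\ell\}}(\tfrac12,F\times\nu)\,\alpha(\nu),
\end{align*}
with $C'\neq0$ independent of $n$ and $\nu$. Here $\alpha(\nu)$ is the local Bessel integral at $\ell$ of a translate of the spherical vector. In particular $L(\frac12,F\times\nu_0)\neq0$.

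The torus $K_\ell^\times/\Q_\ell^\times$ is compact, and the unipotent integral stabilizes on a compact open subgroup \cite{Li}. So $(\ell+1)\alpha(\nu)$ is a finite sum of products of powers of $\ell$, roots of unity, and values of the spherical function. Each of these values is a Hecke eigenvalue divided by the degree of the Hecke operator. The eigenvalue is integral away from $\ell$, and the prime-to-$\ell$ part of the degree divides $(\ell+1)^2(\ell^2+1)$. Therefore $(\ell+1)^3(\ell^2+1)\alpha(\nu)$ is algebraic and integral away from $\ell$.

Divide the formula for $\nu$ by the formula for $\nu_0$. The number $\alpha(\nu_0)$ and the Euler factor of $F\times\nu_0$ at $\ell$ are fixed nonzero algebraic numbers. So when $n\geq 1$ and $R(\nu)\neq0$, the ratio in the theorem is $R(\nu)^2/\alpha(\nu)$ times a power of $\ell$ and a fixed nonzero algebraic number. The theorem follows.
\end{proof}

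\end{document}
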